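# Universality of the realizability problem for tropical surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A weighted fan is *realizable up to scale* if a positive multiple of it is the tropicalization of an irreducible complex variety. We construct a single two-dimensional fan in $\mathbb R^4$ on which this condition is arbitrarily complicated: every recursively enumerable set of triadic points of a given simplex is an affine slice of the set of realizable weights. The same holds for the classes of irreducible surfaces in a single smooth projective toric fourfold. In particular, the algebraic Steenrod problem is undecidable on that one variety. As an application of the construction, we show that $B$-realizability over the Novikov field is undecidable for tropical surfaces in a fixed $\mathbb R^n$.

## 1 Introduction

Tropicalization turns a subvariety of an algebraic torus into a balanced polyhedral complex, and the realizability problem asks which complexes arise. Hicks [Hic22] approaches this problem through mirror symmetry. He calls $V\subset\mathbb R^n$ *$B$-realizable* if it is the image under the valuation of a closed analytic subset of $(\Lambda^*)^n$, where $\Lambda$ is the Novikov field. Assuming an extension of family Floer theory, he proves that $V$ is $B$-realizable when it has an unobstructed Lagrangian lift. This recovers the known criteria for smooth hypersurfaces and genus zero curves.

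One would like criteria in higher dimension and codimension. This paper determines how complicated the answer is in the first such case, surfaces in $\mathbb R^4$. We begin by reviewing two forms of the problem.

#### Realizing weighted fans

Hypersurfaces and one-dimensional fans are always realizable. For curves which are not fans there are criteria in low genus [NS06, Spe14]. Katz and Payne [KP11] showed that the realizations of a fan with *prescribed* weights are parameterized by a scheme of finite type, which can have arbitrary singularities. Their existence is therefore decidable.

This finiteness is lost when the weights may be rescaled, or are forgotten as in the definition of $B$-realizability. Yu [Yu17] related these versions of the problem to algebraic matroids. Boege and Yashfe [BY26] proved that recognizing algebraic matroids is undecidable in positive characteristic. In characteristic zero, where we work, algebraic matroids are linear and can be recognized.

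#### Prime homology classes

A real homology class on a smooth projective variety is *prime* if a positive multiple of it is the class of an irreducible subvariety. Describing the prime classes is the *algebraic Steenrod problem*. Huang, Huh, Michałek, Wang and Wang [HHMWW25] solved it for surfaces in $(\mathbb P^1)^4$, and in every product of projective spaces. There, a rational class is prime exactly when it satisfies the inequalities coming from positivity and the Hodge index theorem.

On any fixed variety, the rational prime classes form a recursively enumerable set. Indeed, whether a given integral class contains an irreducible subvariety is decided by elimination theory on a Chow variety. Our results give a converse.

### 1.1 Results

Let $\Delta^k=\{t\in\mathbb R^{k+1}_{\ge0}:\sum t_i=1\}$. A point of $\Delta^k$ is *triadic* if its coordinates lie in $\mathbb Z[1/3]$.

**Theorem A** (Restatement of Theorem 6.1). *For each $k\ge1$ there is a rational two-dimensional fan in $\mathbb R^4$ with the following property. For every recursively enumerable set $\mathcal A$ of triadic points of $\Delta^k$, there is an injective affine family $(W_t)_{t\in\Delta^k}$ of nonnegative balanced weights on this fan, defined over $\mathbb Q$, such that*
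$$W_t\text{ is realizable up to scale}\iff t\in\mathcal A .$$

**Theorem B** (Restatement of Theorem 6.3). *For each $k\ge1$ there is a smooth projective toric fourfold $X$ with the following property. For every such $\mathcal A$, there is an injective affine map $\eta:\Delta^k\to H_4(X,\mathbb R)$, defined over $\mathbb Q$, such that $\eta(t)$ is prime if and only if $t\in\mathcal A$. Every $\eta(t)$ is a limit of prime classes.*

The last sentence shows that no closed condition, such as the Hodge index theorem, distinguishes the two cases.

**Corollary C** (Restatement of Corollary 6.4). *There is a smooth projective toric fourfold $X$ for which no algorithm decides whether a class in $H_4(X,\mathbb Z)$ is prime. The least multiple of a prime class represented by an irreducible surface has no computable bound.*

The construction also applies to the notion used in [Hic22].

**Theorem D** (Restatement of Theorem 6.5). *There is an integer $n$ such that no algorithm decides whether a two-dimensional tropical fan in $\mathbb R^n$ is $B$-realizable.*

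None of these results uses Floer theory or any unproved assumption. The table places them among the known cases.

| Problem | Setting | Answer |
|---|---|---|
| Realizability with prescribed weights | all fans | decidable, by [KP11] |
| Prime surface classes | products of projective spaces | explicit inequalities [HHMWW25] |
| Prime surface classes | one toric fourfold | universal (Theorem B) |
| $B$-realizability | hypersurfaces | always |
| $B$-realizability | surfaces in one $\mathbb R^n$ | undecidable (Theorem D) |

### 1.2 Outline

Section 2 computes the tropicalization of a colored arrangement of translated subtori of $(\mathbb C^*)^2$. Such a fan can force the arrangement to contain a finite cyclic group without recording its order.

Section 3 gives coloring rules which force a halting computation to take place in this group. They use a $3$-adic Sudoku puzzle. This idea is due to Greenfeld and Tao [GT22, GT23], with a precursor in [AL74]. We prove the variant that we need.

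Section 4 builds arrangements whose weights record only the input of the computation. Section 5 recovers the computation from an arbitrary realization. Section 6 deduces the theorems, and two auxiliary lemmas are proved in the appendices.

## 2 A guided calculation: colored arrangements

Let $T=(\mathbb C^*)^2$. A *direction* is a primitive integral linear form $n$ in $x,y$. It defines a character $\chi_n$ of $T$, and a map $H^2\to H$ for every abelian group $H$. A *line* of direction $n$ is a fiber of $\chi_n$.

Fix a finite set of pairwise non-proportional directions, including $x$ and $y$. Give each a finite *palette* $\mathcal C_n$, and put $\mathcal C=\bigsqcup\mathcal C_n$. Write $n_\alpha$ for the direction of a color $\alpha$. An *arrangement* is a finite set of lines, each colored from the palette of its direction.

A *pattern* is a set $\pi\subset\mathcal C$ with at most one color from each palette. A direction is *present* in $\pi$ if its palette meets $\pi$. The pattern of a point is the set of colors of the lines through it.

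An arrangement has *statistics $(\delta,\mu)$ at scale $D$* if it has $D\delta_\alpha$ lines of each color $\alpha$, and $D^2\mu_\pi$ points of each pattern $\pi$ with $|\pi|\ge2$. Pulling back by the $j$-th power map of $T$ preserves the statistics and replaces $D$ by $jD$. For colors of different directions, counting intersections gives
$$\sum_{\pi\supset\{\alpha,\alpha'\}}\mu_\pi=|\det(n_\alpha,n_{\alpha'})|\,\delta_\alpha\delta_{\alpha'}.\tag{1}$$

Suppose that the $\delta_\alpha$ are positive integers. In $\mathbb R^2\times\mathbb R^{\mathcal C}$, put $e_\pi=\sum_{\alpha\in\pi}e_\alpha$ and
$$\Phi(q)=\Big(q,\ \sum_\alpha\delta_\alpha\min(0,n_\alpha(q))\,e_\alpha\Big).$$
Let $V(\delta,\mu)$ consist of the following weighted cones.

1. $\Phi(\sigma)$ with weight $1$, for each sector $\sigma$ into which the lines $n=0$ cut $\mathbb R^2$.
2. $\operatorname{cone}(\Phi(q),e_\alpha)$ with weight $\delta_\alpha$, for both primitive vectors $q$ with $n_\alpha(q)=0$.
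3. $\operatorname{cone}(e_\alpha,e_\pi)$ with weight $\mu_\pi$, for $\alpha\in\pi$ and $|\pi|\ge2$.

Let $z_\alpha$ be the $\alpha$-th coordinate minus $\delta_\alpha\min(0,n_\alpha(q))$. The cone containing a given point can be read off from $q$ and the $z_\alpha$, so these cones form a fan.

**Lemma 2.1.** *If an arrangement has statistics $(\delta,\mu)$, then $V(\delta,\mu)$ is realizable up to scale.*

*Proof.* Let $g_\alpha=\prod(\chi_{n_\alpha}-s)$, where the product runs over the lines $\chi_{n_\alpha}=s$ of color $\alpha$. Map the complement of the arrangement to a torus by $(\chi_x^D,\chi_y^D,(g_\alpha))$.

Compactify $T$ by a smooth toric surface whose rays include the kernels of all directions, and blow up every point lying on at least two lines. The boundary has simple normal crossings. The vector of orders of our functions is $D\Phi(q)$ along the toric divisor of $q$. It is $e_\alpha$ along a line of color $\alpha$, and $e_\pi$ along the exceptional curve over a point of pattern $\pi$.

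By geometric tropicalization [Cue11, Theorems 2.5 and 2.8], each node of the boundary contributes the cone on its two vectors, weighted by their lattice index. The sum of these contributions is the tropicalization of the image times the degree of the map. Here that sum is $D^2V(\delta,\mu)$. ∎

**Example 2.2** (Running example). Take the directions $x,y,x+y$, with one color each. Let $S_n\subset\mathbb C^*$ be the nonempty set of values of $\chi_n$ on the lines. If no point lies on exactly two lines, then
$$S_xS_y\subset S_{x+y},\qquad S_{x+y}S_y^{-1}\subset S_x,\qquad S_{x+y}S_x^{-1}\subset S_y .$$
The group $H$ generated by the ratios in $S_y$ preserves $S_x$, so it is finite. The ratios in $S_x$ preserve $S_y$, so they lie in $H$. Hence all three sets are cosets of $H$. The statistics at scale $|H|$ do not depend on $H$.

## 3 Computations on finite cyclic groups

### 3.1 A Sudoku puzzle

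The twelve *Sudoku directions* form four classes $\{L+3jL':j=0,1,2\}$, where $(L,L')$ is one of
$$(x,y),\qquad(x+y,y),\qquad(x+2y,y),\qquad(y,x).$$
Modulo $3$, the classes give the four directions in $\mathbb F_3^2$.

Twelve bits indexed by these directions form a *Sudoku pattern* if, for some bit $\varepsilon$ and some class, the nine bits outside the class equal $\varepsilon$ and at least two bits inside it equal $1-\varepsilon$.

**Lemma 3.1.**

*(a) Let $\nu$ be the $3$-adic valuation on $\mathbb Z/3^K$, with $\nu(0)=K$. For $0\ne P\in(\mathbb Z/3^K)^2$, the bits $\nu(n(P))\bmod2$ form a Sudoku pattern.*

*(b) There are no locally constant functions $G_n:\mathbb Z_3\to\{0,1\}$, all vanishing on the units, such that $(G_n(n(P)))_n$ is a Sudoku pattern for every $P\in\mathbb Z_3^2$.*

*Proof.* (a) Write $P=3^sP'$ with $P'$ primitive and $s<K$. Exactly one class has $L(P')\equiv0\bmod3$. For this class $L'(P')$ is a unit, so exactly two of the numbers $L(P')+3jL'(P')$ have valuation one.

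(b) Suppose that all $G_n$ equal $\varepsilon$ on the units, and put $A_n=\{\xi:G_n(3\xi)=\varepsilon\}$. We will find $P_1$ with $A_n\subset n(P_1)+3\mathbb Z_3$ for all $n$. The functions $G_n(3\xi+3n(P_1))$ then satisfy the same hypotheses, with $1-\varepsilon$ in place of $\varepsilon$. Repeating this, $G_x$ takes both values on arbitrarily small balls, which is impossible.

Fix a class, and take $P$ with $L(P)=3\xi$ and $L'(P)=\zeta$ a unit. The nine bits outside the class equal $\varepsilon$, so at least two bits inside it equal $1-\varepsilon$. Thus $\xi+j\zeta\in A_{L+3jL'}$ for at most one $j$. As $\xi$ and the unit $\zeta$ are arbitrary, elements of two different sets $A_n$ of this class are congruent modulo $3$. Call the class *active* if at least two of its sets are nonempty. In that case all three lie in a single residue class $r$.

Now consider the pattern at $3P$. It cannot have at least two bits $1-\varepsilon$ in every class: its three constant classes would equal $1-\varepsilon$, and the fourth would then contain two bits $\varepsilon$. So some class contains two bits $\varepsilon$. This class is active, and $L(P)\equiv r\bmod3$.

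Hence the lines $L=r$ of the active classes cover $\mathbb F_3^2$. Three lines of distinct directions cover at most seven points, so all four classes are active. The last three lines must meet each line parallel to, and distinct from, the first in three different points. Their pairwise intersections therefore lie on the first line. So all four lines share a point, and any lift of it serves as $P_1$. ∎

### 3.2 The rules

Fix a recursively enumerable language $\mathcal L$ of nonempty words in $\{0,\dots,k\}$. An *input letter* is an element of $\{0,\dots,k\}\times\{0,1\}$. The *code* of a word $\gamma^1\cdots\gamma^\ell$ is the row
$$\mathtt s,\ (\gamma^1,0),\ \dots,\ (\gamma^{\ell-1},0),\ (\gamma^\ell,1).$$
The next lemma is proved in Appendix A.

**Lemma 3.2.** *There are a finite alphabet containing $\#$, $\mathtt s$ and the input letters, and a set $\Theta$ of $2\times2$ blocks containing the all-$\#$ block, with the following properties. Call a configuration on $\mathbb Z^2$ valid if all its $2\times2$ blocks lie in $\Theta$.*

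*(a) In a doubly periodic valid configuration, every $\mathtt s$ begins the code of a word in $\mathcal L$.*

*(b) For each word in $\mathcal L$ there is a valid configuration which equals $\#$ outside a rectangle. The bottom row of the rectangle begins with the code of the word, and $\mathtt s$ and the input letters occur nowhere else.*

The *main directions* are the Sudoku directions together with
$$u=x-y,\qquad v=x-2y,\qquad w=u+v.$$
A color in a Sudoku direction $n$ consists of:

- a residue $r_n\in\mathbb F_3$;
- label bits $l^i_n$ and flag bits $f^i_n$, for $i=0,1,2$;
- a mark $\beta_n\in\{0,1\}$ and a datum $\gamma_n\in\{0,\dots,k\}$;
- a block $Q_n\in\Theta$.

A color in direction $u$ is a pair $(r_u,\gamma_u)$. The directions $v$ and $w$ have one color each.

Write $\theta$ for the upper right entry of $Q_x$. In $\mathbb F_3^2$, put $O_0=O_2=(0,0)$ and $O_1=(0,1)$. We impose the following rules on a choice of one color in every main direction.

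- **(R1)** For some $\rho\in\mathbb F_3^2$, we have $r_n=n(\rho)$ for $n=u$ and all Sudoku directions $n$.
- **(R2)** For each $i$, either all twelve flags $f^i_n$ equal $1$, or the labels $l^i_n$ form a Sudoku pattern. If $r_n\ne n(O_i)$, then $l^i_n=f^i_n=0$.
- **(R3)** If $f^0_y=1$, then $Q_{x+y}=Q_x$. If $f^1_y=1$, the left column of $Q_{x+y}$ is the right column of $Q_x$. If $f^2_y=1$, the bottom row of $Q_{x+y}$ is the top row of $Q_x$.
- **(R4)** It is not the case that exactly two of $\beta_x,\beta_y,\beta_{x+y}$ equal $1$. If $\beta_y=1$, then $\gamma_u=\gamma_x$.
- **(R5)** If $f^0_x=f^0_y=1$, then $\theta=\mathtt s$ and $\beta_y=1$.
- **(R6)** If $\theta=\mathtt s$, then $\beta_x=1$. If $\theta$ is an input letter, then $\theta=(\gamma_x,\beta_x)$.

A *coloring* over a finite cyclic group $H$ is a family of maps $H\to\mathcal C_n$, one for each main direction. Its pattern at $P\in H^2$ consists of the colors of the elements $n(P)$. It is a *solution* if the rules hold at every $P$.

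### 3.3 Solutions and words

**Proposition 3.3.** *Let $\gamma^1\cdots\gamma^\ell$ be a word whose length is a power of $3$. For all large $K$ there is a coloring over $\mathbb Z/3^K$ with $r_u(\xi)=\xi\bmod3$ and $\gamma_u(\xi)=\gamma^{\xi\bmod\ell}$, which obeys the rules at all but three points. If the word lies in $\mathcal L$, it can be taken to be a solution.*

*Proof.* In all relevant directions put $r_n(\xi)=\xi\bmod3$ and $\gamma_n(\xi)=\gamma^{\xi\bmod\ell}$. Let $\beta_n(\xi)=1$ exactly when $\ell\mid\xi$. For a multiple $h$ of $3$, set
$$P_0=(0,0),\quad P_1=(0,1),\quad P_2=(0,h),\qquad l^i_n(\xi)=\nu(\xi-n(P_i))\bmod2 .$$
Take all flags zero and all blocks equal to the all-$\#$ block. By Lemma 3.1(a), the rules then fail only at $P_0,P_1,P_2$.

Suppose that the word lies in $\mathcal L$. Take the rectangle of Lemma 3.2(b), with $\mathtt s$ at the origin. Choose $h\ge\text{width}+2$ and $3^K\ge h(\text{height}+2)$. Then $(i,j)\mapsto i+hj$ embeds the rectangle and its border in $\mathbb Z/3^K$. Copy the entries there, and put $\#$ elsewhere.

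Let $Q_n(\xi)$ have top row the entries at $\xi-1,\xi$, and bottom row the entries at $\xi-1-h,\xi-h$. These blocks lie in $\Theta$. Let $f^i_n(\xi)=1$ exactly when $\xi=n(P_i)$. Now (R2) holds at the $P_i$ too, and (R3), (R5), (R6) hold by construction. ∎

**Proposition 3.4.** *Suppose that a solution over $H$ has nonconstant $r_u$. Then some word of $\mathcal L$, of length a power of $3$, has the same letter frequencies as $\gamma_u$ has on $H$. Moreover, $\gamma_u$ is determined by the colors in directions $x$ and $y$.*

*Proof.* By (R1), $r_{x+y}(\xi+\zeta)=r_x(\xi)+r_y(\zeta)$. So there are a homomorphism $\varphi:H\to\mathbb F_3$ and a vector $\rho_0$ with $r_n=\varphi+n(\rho_0)$. Since $r_u$ is nonconstant, $\varphi\ne0$. Let $H_3$ be the $3$-primary part of $H$, and choose a surjection $\mathbb Z_3\to H_3$ along which $\varphi$ is reduction modulo $3$.

Pull the labels back to $\mathbb Z_3$ and translate the origin. Then (R2) and Lemma 3.1(b) show that, for each $i$, every coset of $H_3^2$ contains a point at which all flags $f^i_n$ equal $1$.

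By (R5) and (R6), $\beta_x=\beta_y=1$ at such points for $i=0$. By (R4) and the argument of Example 2.2, the sets $\{\beta_x=1\}$ and $\{\beta_y=1\}$ are cosets of one subgroup $H'$. The first meets every coset of $H_3$, so $H_3\to H/H'$ is onto, and $\ell=[H:H']$ is a power of $3$.

By (R4), $\gamma_u(\xi-\zeta)=\gamma_x(\xi)$ whenever $\beta_y(\zeta)=1$. Thus $\gamma_x$ is $H'$-invariant and $\gamma_u$ is a translate of it. This proves the last assertion.

Choose fully flagged points $(x_i,y_i)\in H_3^2$, and put $\tau_j=y_j-y_0$. By (R2), $\varphi(\tau_1)=1$, so $\tau_1$ generates $H_3$. By (R3), the blocks $Q_x(x_0+i\tau_1+j\tau_2)$ overlap consistently. They form a doubly periodic valid configuration
$$\omega(i,j)=\theta(x_0+i\tau_1+j\tau_2),\qquad\omega(0,0)=\mathtt s .$$
Each $\mathtt s$ in row $0$ begins the code of a word in $\mathcal L$. The marks in this row recur with period exactly $\ell$. By (R6), the word therefore has length $\ell$ and lists one full period of $\gamma_x$. ∎

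## 4 Geometric realization

### 4.1 The fan and its weights

We add four *frame directions*:
$$b=4x-3y,\qquad a=b+u,\qquad a+b,\qquad c=b-v .$$
All nineteen directions are primitive and pairwise non-proportional. Both $(u,v)$ and $(a,b)$ are bases of the lattice of forms, while $|\det(b,c)|=5$ and $|\det(a,c)|=7$. The colors of $a$ and $b$ are residues $r_a,r_b\in\mathbb F_3$. The directions $a+b$ and $c$ have one color each.

A pattern is *allowed* if it satisfies three conditions.

- **(F1)** If two of $a,b,a+b$ are present, then all three are, and $u$ is present with $r_u=r_a-r_b$.
- **(F2)** If $b$ and $c$ are present, so is $v$. If $a$ and $c$ are present, so is $w$.
- **(F3)** If $u,v,w$ are present, then all main directions are present and (R1)–(R6) hold.

An allowed pattern is *free* if it has at least three colors and no frame direction. Let $\kappa$ be the largest absolute determinant of two directions. For $t\in\Delta^k$, define $\mu_\pi(t)$ for $|\pi|\ge3$ as follows.

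- For free $\pi$, put $\mu_\pi=9\kappa+\kappa\sum\mu_{\pi'}$, summing over the free $\pi'$ with $|\pi'|>|\pi|$.
- For allowed $\pi$ with directions exactly $a,b,a+b,u$, put $\mu_\pi=t_{\gamma_u}$.
- For $\pi$ with directions exactly $b,c,v$, put $\mu_\pi=15$. For directions exactly $a,c,w$, put $\mu_\pi=21$.
- Put $\mu_\pi=0$ otherwise.

Let $\delta_\alpha=1$ for the colors of $a$ and $b$, and $\delta_\alpha=3$ for $a+b$ and $c$. For main colors, let $\delta_\alpha$ be a fixed large integer, at least $3+2\sum_{\text{free}}\mu_\pi$.

Define $\mu_\pi$ for $|\pi|=2$ by (1). For two frame colors this gives $0$, except for the allowed pair of directions $a+b,c$, where it is positive. All other pairs are allowed, and have positive weight once the main $\delta_\alpha$ are large.

Let $\Sigma$ consist of the cones of types 1 and 2 in Section 2, and those of type 3 with $\pi$ allowed. Then
$$V_t=V(\delta,\mu(t))$$
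is a nonnegative weighting of the fixed fan $\Sigma$, and $t\mapsto V_t$ is affine and injective.

### 4.2 Arrangements with prescribed statistics

**Proposition 4.1.** *Let a word, of length a power of $3$, have frequency vector $t$ along each residue class of positions modulo $3$. Then $(\delta,\mu(t))$ is a limit of statistics $(\delta,\mu')$ of arrangements. If the word lies in $\mathcal L$, some arrangement has statistics exactly $(\delta,\mu(t))$.*

*Proof.* Suppose first that the word lies in $\mathcal L$. Take the solution of Proposition 3.3, and put $M=3^K$ and $D=M/3$.

*Step 1: the initial arrangement.* Take all the lines
$$\chi_n^M=1\ \ (n\text{ main}),\qquad\chi_n^M=2\ \ (n=a,b,c),\qquad\chi_{a+b}^M=4 .$$
Index the lines of each direction by $\mathbb Z/M$, using the argument of $\chi_n$. Color the main lines by the solution, and the lines of directions $a,b$ by their index modulo $3$.

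A point on two main lines has coordinates of modulus one, so it lies on no frame line. If it lies on lines of directions $u$ and $v$, its coordinates are $M$-th roots of unity, and its pattern is one of the patterns of the solution. Otherwise no condition applies to it.

At a point on two frame lines, the vector $(\log|\chi_x|,\log|\chi_y|)$ is nonzero. It is killed by

- $u$, for two of $a,b,a+b$;
- $v$, for $b,c$;
- $w$, for $a,c$;
- $u+2v$, for $a+b,c$.

These cases are mutually exclusive, and $u+2v$ is not one of our directions. In the first three cases the point lies on a line of direction $u$, $v$, $w$ respectively, and on no other main line.

Thus every pattern is allowed. Counting intersections shows that each pattern with $|\pi|\ge3$ containing a frame color occurs exactly $D^2\mu_\pi(t)$ times. Here we use that $\gamma_u$ has frequency vector $t$ on each residue class. Each free pattern occurs at most $9\kappa D^2$ times, and each main color at most $3D$ times.

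*Step 2: adjusting the free patterns.* For free $\pi$, a *$\pi$-packet of size $j$* consists of the lines $\chi_n^j=1$ for $n$ present in $\pi$, colored by $\pi$. It has $gj^2$ points of pattern $\pi$, where $g\ge1$ depends only on $\pi$.

Its other patterns are proper subsets of $\pi$, and each occurs at most $\kappa j^2$ times. They are allowed, because a point on its lines of directions $u$ and $v$ lies on a line of every direction of the packet. A generic translate of a packet meets a given arrangement only in double points, and these are allowed.

Treat the free patterns in order of decreasing size. Suppose that $\pi$ currently occurs $D^2\mu_\pi-e$ times, with $e\ge0$. Pull everything back by the $g$-th power map, so that $g\mid e$. By Lagrange's theorem, $e/g=j_1^2+\dots+j_4^2$. Add generic translates of $\pi$-packets of these sizes.

Now $\pi$ occurs exactly $D^2\mu_\pi$ times. We have added at most $\kappa\mu_\pi D^2$ points of any smaller free pattern, and at most $\sum j_i\le2\mu_\pi D$ lines of any color. The definition of the $\mu_\pi$ guarantees $e\ge0$ at every stage.

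*Step 3: adjusting the colors.* Each main color now occurs at most $D\delta_\alpha$ times. Add generic single lines to reach equality. The numbers of double points are then correct by (1).

For a word not known to lie in $\mathcal L$, apply the same steps to the first coloring of Proposition 3.3. The only discrepancy for $|\pi|\ge3$ comes from its three exceptional points, which contribute at most $27/9^K$ to the statistics. Let $K\to\infty$. ∎

Every triadic $t$ comes from such a word: take a word with frequency vector $t$ and repeat each letter three times. Triadic points are dense. By Lemma 2.1, every $V_t$ is therefore a limit of multiples of tropicalizations, and in particular is balanced.

## 5 Faithfulness: reading a word from a surface

Let $p:\mathbb R^2\times\mathbb R^{\mathcal C}\to\mathbb R^r$ be an integral linear map which is injective on the span of any two cones of $\Sigma$. The identity is one such map, and a generic map to $\mathbb R^4$ is another. Then $p\Sigma$ is a simplicial fan isomorphic to $\Sigma$.

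Let $Y\subset(\mathbb C^*)^r$ be an irreducible surface with $\operatorname{Trop}(Y)\subset|p\Sigma|$. Its closure in the toric variety of $p\Sigma$ is proper [Tev07]. Let $S$ be a smooth projective resolution of that closure.

A function $\psi$ on $|\Sigma|$, linear and rational on each cone, defines a toric $\mathbb Q$-Cartier divisor. Write $[\psi]$ for its pullback to $S$. If $\psi\ge0$, then $[\psi]$ is effective. A point lies on it exactly when $\psi$ is nonzero on the cone whose orbit contains the image of the point. Put
$$F_n=[\max(0,n)],\qquad F'_n=[\max(0,-n)],\qquad Z_\alpha=[z_\alpha].$$
Let $E_\pi$ be given by the function which is $1$ at $e_\pi$ and zero on all other rays. For fixed $n$, the divisors $F_n$, $F_n'$ and $Z_\alpha$ ($\alpha\in\mathcal C_n$) are pairwise disjoint, since at most one of their functions is nonzero on each cone.

Call $Y$ *adapted* if the following hold.

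- **(H1)** $[m]$ is numerically trivial for every rational linear function $m$.
- **(H2)** $[x]$ and $[y]$ have nonzero multiples which are principal.
- **(H3)** $F_x\cdot F_y>0$.

Under (H1) we have $F_n\equiv F'_n$ and $Z_\alpha\equiv\delta_\alpha F_{n_\alpha}$.

### 5.1 Recovering the torus

When $r=4$, the coordinates $\chi_x,\chi_y$ are lost under $p$. The weights allow us to recover them.

**Lemma 5.1.** *If $\operatorname{Trop}(Y)=\lambda\,p_*V_t$ with $\lambda>0$, then $Y$ is adapted and $E_\pi^2=-\lambda\mu_\pi(t)$.*

*Proof.* Intersection numbers of toric divisors on $S$ are computed on $\operatorname{Trop}(Y)$ [FS97, KP11]. By the projection formula [AR10], they equal $\lambda$ times the corresponding numbers on $V_t$. Hence
$$[m]\cdot[\psi]=0\quad(m\text{ linear}),\qquad F_n\cdot F_{n'}=\lambda|\det(n,n')| .$$
Taking $m$ to be the $\alpha$-th coordinate, for $\alpha\in\pi$, gives $0=[m]\cdot E_\pi=E_\pi^2+\lambda\mu_\pi$.

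The divisor $[m]$ has square zero, and is orthogonal to $F_x+F_y$, which has positive square. The Hodge index theorem gives (H1). It remains to prove (H2).

We use Totaro's theorem [Tot00, Theorem 2.1]. It states that three or more pairwise disjoint connected nonzero effective divisors, with proportional rational classes, are rational multiples of fibers of a morphism to a curve.

The connected components of $F_n$, $F_n'$ and $Z_\alpha$, for $\alpha\in\mathcal C_n$, have square zero and are mutually orthogonal. They are therefore proportional, again by the Hodge index theorem. We obtain morphisms $f_n:S\to C_n$ with $[n]=f_n^*\mathfrak d_n$, where $\mathfrak d_n$ is a nonzero $\mathbb Q$-divisor of degree zero.

Let $\omega_n$ be the logarithmic differential on $C_n$ with residue divisor $\mathfrak d_n$ and purely imaginary periods. The form
$$f_x^*\omega_x+f_y^*\omega_y-f_{x+y}^*\omega_{x+y}$$
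has no residues and has imaginary periods, so it vanishes.

For $n=x,y,x+y$, put $C_n^\circ=C_n\setminus\operatorname{supp}\mathfrak d_n$, and let $U\subset S$ be the intersection of their preimages. Let $J$ be the cokernel of the map of quasi-Albanese varieties [Iit76]
$$\operatorname{Alb}(U)\to\textstyle\prod_n\operatorname{Alb}(C_n^\circ).$$
The vanishing above shows that $(\omega_x,\omega_y,-\omega_{x+y})$ descends to an invariant form on the semiabelian variety $J$. So each $C_n^\circ\to J$ is nonconstant. Let $A_n$ be the closure of its image.

The three maps have constant sum on $U$, and $(f_x,f_y)$ is dominant by (H3). Thus $A_x+A_y$ lies in a translate of the curve $-A_{x+y}$. It follows that $A_x$ is invariant under differences of points of $A_y$. Hence it is a coset of a connected one-dimensional subgroup.

The invariant form on this subgroup pulls back to $\omega_x$, which has a pole. So the subgroup is $\mathbb C^*$, and $\omega_x$ is a constant multiple of $d\log h$ for a rational function $h$. Comparing residues, a multiple of $\mathfrak d_x$ is principal. The same argument applies to $y$. ∎

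### 5.2 Recovering the coloring

The colored divisors may live on ramified covers of $T$. The next lemma shows that such covers cannot evade the rules.

**Lemma 5.2.** *Let $Y$ be adapted. After replacing $S$ by a generically finite cover, there are algebraically independent functions $\chi_x,\chi_y$ on $S$ and factorizations $\chi_n:S\to C_n\to\mathbb P^1$ through smooth curves, with the following properties.*

*(a) Each $Z_\alpha$ is the pullback of a nonzero effective $\mathbb Q$-divisor on $C_{n_\alpha}$ lying over $\mathbb C^*$. Give the points of this divisor the color $\alpha$.*

*(b) For every $P\in T$ and every choice of points of the $C_n$ over the $\chi_n(P)$, the colors of these points form an allowed pattern.*

*Proof.* By (H2), choose $\chi_x,\chi_y$ whose divisors are the same positive multiple of $[x]$ and $[y]$. The zeros and poles of $\chi_n$ are disjoint, so $\chi_n$ is a morphism to $\mathbb P^1$. By (H3), $\chi_x$ and $\chi_y$ are algebraically independent.

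Let $S\to C_n\to\mathbb P^1$ be the Stein factorization. For $\alpha\in\mathcal C_n$, the divisor $Z_\alpha\equiv\delta_\alpha F_n$ is nonzero, has square zero, and misses the fibers over $0$ and $\infty$. Zariski's lemma gives (a).

Choose $j$ divisible by the degrees of the Galois closures of all the covers $C_n\to\mathbb P^1$. Adjoin $j$-th roots of $\chi_x$ and $\chi_y$, and take them as the new $\chi_x,\chi_y$. Replace each $C_n$ by the curve obtained by adjoining the resulting root of $\chi_n$.

By Abhyankar's lemma, the new covers $C_n\to\mathbb P^1$ are unramified over $0$ and $\infty$. Their monodromy groups $\Gamma_n$ are therefore generated by conjugates of loops around points of $\mathbb C^*$.

Consider the finite flat cover
$$\widetilde T=T\times_{\prod\mathbb P^1}\textstyle\prod_nC_n\longrightarrow T,$$
with monodromy group $\Gamma\subset\prod\Gamma_n$. Since $\chi_n$ has connected fibers on $T$, the group $\Gamma$ surjects onto each $\Gamma_n$. A small loop around a general point of the line $\chi_n=s$ acts as the loop around $s$ in $\Gamma_n$, and trivially in the other factors. Hence $\Gamma=\prod\Gamma_n$, and $\widetilde T$ is irreducible.

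Let $S^\circ\subset S$ be the preimage of $T$. The map $S^\circ\to\widetilde T$ is proper and dominant, so it is surjective. Any choice of points as in (b) thus comes from a point of $S^\circ$.

The cone of $\Sigma$ attached to this point lies in $\{q=0\}$. The colors $\alpha$ with $z_\alpha\ne0$ on such a cone form the empty set, a singleton, or an allowed pattern of type 3. The first two are allowed as well. ∎

**Proposition 5.3.** *If $Y$ is adapted, there is a solution with nonconstant $r_u$ over some finite cyclic group $H$. If $\operatorname{Trop}(Y)=\lambda\,p_*V_t$, then the frequency vector of $\gamma_u$ on $H$ is $t$.*

*Proof.* Let $S_n\subset\mathbb C^*$ be the image of the colored points of $C_n$. By (F1), Lemma 5.2(b) and Example 2.2, the sets $S_a$, $S_b$, $S_{a+b}$ are cosets of a finite group $H\subset\mathbb C^*$.

Fix $s_c\in S_c$. By (F1) and (F2), all points of $C_u$, $C_v$, $C_w$ over the cosets
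$$S_a/S_b,\qquad S_b/s_c,\qquad S_a/s_c$$
respectively are colored. The conditions $\chi_u\in S_a/S_b$ and $\chi_v\in S_b/s_c$ define a coset of $H^2$ in $T$, and on it $\chi_w\in S_a/s_c$.

For each main line meeting this coset, choose a point of $C_n$ above it. By (F3), these points are colored, and their colors form a solution over $H$. All three colors of $b$ occur, so (F1) shows that $r_u$ is nonconstant. By the last assertion of Proposition 3.4, $\gamma_u$ does not depend on the points chosen in $C_u$.

Now suppose that $\operatorname{Trop}(Y)=\lambda\,p_*V_t$. We must show that multiplicities do not distort the frequencies. Put $Z_n=\sum_{\alpha\in\mathcal C_n}Z_\alpha$. Let $E=\sum E_\pi$, summed over the allowed patterns in which $a$ and $b$ are present.

By (F1), the function defining $E$ is the minimum of any two of the functions defining $Z_a$, $Z_b$, $Z_{a+b}$. So $Z_a-E$, $Z_b-E$ and $Z_{a+b}-E$ are effective and pairwise disjoint.

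Let $Z_n^s$ be the part of $Z_n$ over $\chi_n=s$. It is numerically $d_n(s)$ times a fiber of $\chi_n$, with $d_n(s)>0$. Let $E_{s,s'}$ be the part of $E$ over the unique point with $(\chi_a,\chi_b)=(s,s')\in S_a\times S_b$. It is contracted in $T$, so it is orthogonal to every $Z_n^s$. The disjointness above, applied to one line of each direction at a time, gives
$$-E_{s,s'}^2=Z_a^s\cdot Z_b^{s'}=Z_a^s\cdot Z_{a+b}^{ss'}=Z_b^{s'}\cdot Z_{a+b}^{ss'} .$$

Any two of $a,b,a+b$ form a basis, so the three intersection numbers of fibers agree. It follows that $d_a(s)=d_b(s')$ for all $s,s'$. Hence $E_{s,s'}^2$ is a negative constant.

The $E_\pi$ are pairwise disjoint. The proportion of pairs $(s,s')$ with $\gamma_u(s/s')=\gamma$ is therefore $\sum E_\pi^2/E^2$, where the sum runs over the summands of $E$ with datum $\gamma_u=\gamma$. By Lemma 5.1, this proportion is $9t_\gamma/9=t_\gamma$. Finally, $s/s'$ is equidistributed in $S_a/S_b$. ∎

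## 6 Universality and $B$-realizability

### 6.1 Weights on a fixed fan

**Theorem 6.1.** *Theorem A holds. Moreover, each $W_t$ is a limit of weightings, on a fixed larger fan, which are realizable up to scale.*

*Proof.* First allow the fan to depend on $\mathcal A$. Let $\mathcal L$ consist of the words whose length is a power of $3$ and whose frequency vector lies in $\mathcal A$. Choose a generic $p$ with target $\mathbb R^4$, and put $W_t=p_*V_t$.

If $t\in\mathcal A$, then $V_t$ is realizable up to scale by Proposition 4.1 and Lemma 2.1. Tropicalization commutes with pushforward along monomial maps, up to their degree [ST08, Theorem 1.1]. So $W_t$ is also realizable up to scale. The statement about limits follows in the same way.

Conversely, suppose that $W_t$ is realizable up to scale. By Lemma 5.1 and Propositions 5.3 and 3.4, some word of $\mathcal L$ has frequency vector $t$. Thus $t\in\mathcal A$.

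To remove the dependence on $\mathcal A$, take an effective enumeration $\mathcal A_1,\mathcal A_2,\dots$ of the recursively enumerable sets of triadic points. Embed $\Delta^k$ in $\Delta^{k+1}$ by
$$\iota_e(t)=\big((1-3^{-e})t,\ 3^{-e}\big).$$
These embeddings have disjoint images, and $\bigcup_e\iota_e(\mathcal A_e)$ is recursively enumerable. Apply the first part to this set, and restrict along $\iota_e$. ∎

### 6.2 Surfaces in a toric fourfold

A homology class does not usually determine the tropicalization of its representatives. We arrange that it does, using projections in the manner of Bieri and Groves [BG84].

**Lemma 6.2.** *Let $\Sigma'$ be a pure two-dimensional rational fan in $\mathbb R^4$. There are a smooth projective toric fourfold $X$ and a rational linear injection $W\mapsto\eta(W)$, from balanced weights on $\Sigma'$ to $H_4(X,\mathbb R)$, with the following property. For $0\ne W\ge0$, the class $\eta(W)$ is prime if and only if $W$ is realizable up to scale.*

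*Proof.* Suppose that $\Sigma'$ has $N$ maximal cones. Choose primitive vectors $k_0,\dots,k_N\in\mathbb Z^4$, any two of which are independent modulo the span of each cone. Let $p_i$ be the quotient by $k_i$. Then
$$|W|=\bigcap_i\big(|W|+\mathbb Rk_i\big).\tag{2}$$
Indeed, a point of the right side lies in $(\sigma+\mathbb Rk_i)\cap(\sigma+\mathbb Rk_j)=\sigma$ for some maximal cone $\sigma$ of $|W|$ and some $i\ne j$.

Choose smooth projective toric threefolds $X_i$ whose fans refine the arrangement of the planes $p_i(\operatorname{span}\sigma)$. We require that every chamber contain a ray in its interior, and that every ray lie in the cone generated by the others.

Choose $X$ smooth and projective, mapping to every $X_i$, and with a subfan refining $\Sigma'$. Let $\eta(W)$ be the class with Minkowski weight $W$ [FS97]. If a surface in the torus has tropicalization contained in $|\Sigma'|$, the Minkowski weight of its closure is its tropicalization [KP11, §2]. This proves one implication.

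Conversely, let $Y\subset X$ be irreducible of class $\lambda\eta(W)$. The nonzero tropical hypersurface $p_{i*}W$ is the corner locus of a convex function, linear on each chamber. So the image $Y_i\subset X_i$ is a prime divisor whose class is $\sum_\rho h_i(u_\rho)D_\rho$, where $h_i$ is a positive multiple of that function.

If $Y_i$ were a boundary divisor, then after adding a linear function $h_i$ would be positive on one ray and zero on all the others. This contradicts convexity. Since no ray is killed by every $p_i$, it also follows that $Y$ meets the torus.

Thus $Y_i$ is defined by a Laurent polynomial. The convex support function $h_i'$ of its Newton polytope agrees with $h_i$ on all rays, after adding a linear function. Convexity gives $h_i'\le h_i$ everywhere. Equality holds at an interior point of each chamber, so $h_i'=h_i$.

Hence $p_i(\operatorname{Trop}Y)=p_i(|W|)$ for all $i$. By (2), $\operatorname{Trop}Y\subset|W|$. Comparing Minkowski weights gives $\operatorname{Trop}Y=\lambda W$. ∎

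**Theorem 6.3.** *Theorem B holds.*

*Proof.* Apply Lemma 6.2 to the fan of Theorem 6.1, and put $\eta(t)=\eta(W_t)$. For tropicalizations supported on any fixed fan, the class of the closure in $X$ depends linearly on the weights. The statement about limits therefore follows from Theorem 6.1. ∎

**Corollary 6.4.** *Corollary C holds.*

*Proof.* Take $k=1$ and a recursively enumerable set $\mathcal A$ which is not recursive. A computable bound on the multiple would reduce primality to finitely many decidable questions about Chow varieties. ∎

The same conclusions hold in every dimension $d\ge2$ and codimension $d'\ge2$. An irreducible subvariety of $X\times\mathbb P^{d-2}\times\mathbb P^{d'-2}$ with class proportional to $\eta\times[\mathbb P^{d-2}]\times[\mathrm{pt}]$ has two-dimensional image in $X$ and is contracted in the last factor. So it has the form $Y\times\mathbb P^{d-2}\times\mathrm{pt}$.

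### 6.3 $B$-realizability

Since $B$-realizability ignores weights, we now encode the input in a slope.

**Theorem 6.5.** *Let $\mathcal H\subset\{2,3,\dots\}$ be recursively enumerable. There are an integer $n$ and a computable sequence of two-dimensional tropical fans $V^N\subset\mathbb R^n$ such that $V^N$ is $B$-realizable if and only if $N\in\mathcal H$. In particular, Theorem D holds.*

*Proof.* Take $k=0$, and let $\mathcal L$ consist of the words $0\cdots0$ of length $3^N$ with $N\in\mathcal H$. Given $N$, add the main direction $x+3^Ny$, with palette $\{0,1\}$. Add one rule to the list used in (F3).

- **(R7)** If $f^0_y=1$, the new color is $1$ exactly when $\theta=(0,1)$. If $f^1_y=1$, it is $1$ exactly when $\theta=\mathtt s$.

Sections 4 and 5 apply unchanged. Let $V^N$ be the resulting $V_t$, where $t$ is the unique point of $\Delta^0$. The ambient dimension $n=2+|\mathcal C|$ does not depend on $N$.

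Suppose that $N\in\mathcal H$. Extend the solution of Proposition 3.3 by giving the new color $1$ only to $\xi=3^N$. Then (R7) holds, so $|V^N|$ is the tropicalization of a complex surface. Its base change to $\Lambda$ is a $B$-realization.

Conversely, suppose that $V^N$ is $B$-realizable. Lemma B.1 below gives a complex surface which is adapted for $p=\mathrm{id}$. Proposition 5.3 then gives a solution.

Use the notation of the proof of Proposition 3.4. By (R7), $\omega(i,0)=\mathtt s$ if and only if $\omega(i+3^N,0)=(0,1)$. Each $\mathtt s$ in row $0$ is also followed by $(0,1)$ at distance $\ell$. So the set of positions of $\mathtt s$ in this row is stable under translation by $\ell-3^N$, and it has period $|H_3|$.

If $\ell\ne3^N$, this set contains $\min(\ell,3^N)$, because $\ell$, $3^N$ and $|H_3|$ are powers of $3$. But that position holds an input letter. Therefore $\ell=3^N$, and $N\in\mathcal H$. ∎

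### 6.4 Limitations and the $A$-model

Theorem B concerns the prime classes themselves and does not determine their closure. The restriction to triadic points comes from Lemma 3.1. The integer $n$ in Theorem D is large, and we do not know whether it can be taken to be $4$.

We construct no Lagrangian submanifolds. Under the family Floer assumption of [Hic22, §6.1], the surfaces $V^N$ with $N\notin\mathcal H$ have no Lagrangian brane lift. If the equivalence between realizability and the existence of an unobstructed lift, conjectured there for curves, extends to surfaces, then the existence of such a lift is undecidable as well.

## Appendix A. Computations as pictures

*Proof of Lemma 3.2.* We use the standard encoding of Turing machine computations by local picture languages; see [GR97]. A rectangular array is *accepted* if, after it is surrounded by $\#$, all its $2\times2$ blocks lie in a prescribed finite set $\Theta$.

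For a machine accepting $\mathcal L$, choose $\Theta$ so that the accepted arrays are as follows. The bottom row is the code of a word, followed by padding. The rows above it are the successive configurations of the machine on that word, written with other letters. The top row is an accepting configuration.

Add the all-$\#$ block to $\Theta$. Delete the blocks whose non-$\#$ entries are exactly three cells or a diagonal pair. Delete also the blocks with $\mathtt s$ at the upper right and a non-$\#$ entry elsewhere. These changes do not affect the accepted arrays, and (b) follows.

For (a), take an $\mathtt s$ in a doubly periodic valid configuration. Its left and lower neighbors are $\#$. By periodicity, the runs of non-$\#$ entries starting there and going right and up are finite.

No block has exactly three non-$\#$ entries. By induction, the rectangle spanned by these two runs contains no $\#$, and its four sides are bordered by $\#$. The corners of the border are $\#$ because diagonal pairs are excluded. So the rectangle is an accepted array. ∎

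## Appendix B. From analytic sets to complex surfaces

**Lemma B.1.** *Let $V=V^N$, and let $Y\subset(\Lambda^*)^n$ be a closed analytic subset with tropicalization $|V|$. There is an irreducible complex surface with tropicalization contained in $|V|$, on which the first two coordinates are algebraically independent.*

*Proof.* Let $Y_1$ be the affinoid part of $Y$ lying over $0\in\mathbb R^n$. Let $Y_0\subset(\mathbb C^*)^n$ be the set of reductions of its points.

Every rational vector outside $|V|$ lies in a full-dimensional unimodular cone $\sigma$ with $\sigma\cap|V|=\{0\}$. Choose monomial coordinates $z_i$ in which $\sigma$ is the positive orthant. Then $Y_1$ is the intersection of $Y$ with the closed unit polydisc, and it is a closed analytic subset of that polydisc.

Finite maps of affinoids have finite reductions, and reduction maps are surjective [BGR84, §§6.3.5, 7.1.5]. So $Y_0$ is Zariski closed in $\mathbb C^n$. It avoids the coordinate hyperplanes, so $z_1\cdots z_n$ has a polynomial inverse on $Y_0$. Hence $\operatorname{Trop}(Y_0)$ misses $\sigma\setminus\{0\}$. This proves $\operatorname{Trop}(Y_0)\subset|V|$.

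Suppose that a nonzero complex Laurent polynomial $g$ in the first two original coordinates vanishes on $Y_0$. By the maximum principle, $\operatorname{val}g\ge2\epsilon>0$ on $Y_1$ for some $\epsilon$.

Consider the part of $Y$ over $[-1,1]^n$ on which $\operatorname{val}g\le\epsilon$. Its tropicalization is closed, as one sees by adding $g$ as a coordinate and applying [Gub07, Proposition 5.2]. It does not contain $0$. But for generic $q$ it contains $s\Phi(q)$ for all small $s>0$, since over that point $\operatorname{val}g$ is a fixed multiple of $s$. This is a contradiction.

So some component of $Y_0$ dominates the torus of the first two coordinates. It is a surface, because its tropicalization has dimension at most two. ∎
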